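\documentclass[a4paper,11pt]{article}
\usepackage[width=15cm]{geometry}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\CC}{\mathscr C}
\newcommand{\CF}{\mathscr F}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The exact threshold for the regularisation of ODEs\\ by fractional Brownian paths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\mathrm dx_t=b(t,x_t)\dd t+\mathrm dw_t$, where $w$ is a sample path of a $d$-dimensional fractional Brownian motion of Hurst index $H\in(0,1)$ and $b$ is bounded in time with values in the Besov--H\"older space $B^\alpha_{\infty,\infty}$. Catellier and Gubinelli proved that the solution is almost surely unique when $\alpha>1-1/(2H)$. We prove existence, path-by-path uniqueness and stability for $\alpha>1/2-1/(2H)$ if $d=1$, and for $\alpha\ge 1-1/(2H)$, endpoint included, if $d\ge2$. Neither range can be enlarged: we give a counterexample to stability for $d=1$, and for $d\geq2$ we rely on a construction of Hess-Childs and Rowan. In particular, in dimension one Davie's uniqueness theorem for bounded measurable drifts holds for every Hurst index.
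\end{abstract}

\tableofcontents

\section{Introduction}

Let $b$ be a bounded measurable vector field and $w$ a sample path of Brownian motion. A theorem of Davie~\cite{Davie} states that, with probability one, the equation
\begin{equation}\label{eq:ode}
x_t=x_0+\int_0^t b(r,x_r)\dd r+w_t,\qquad t\in[0,1],
\end{equation}
has exactly one continuous solution. The competing solutions need not be adapted, and one speaks of \emph{path-by-path} uniqueness. Catellier and Gubinelli~\cite{CG} took for $w$ a path of the fractional Brownian motion (fBm) $B$ of Hurst index $H\in(0,1)$, and for $b$ an element of $\CC^\alpha=B^\alpha_{\infty,\infty}(\RR^d)$. They showed that averaging along $B$ gains almost $1/(2H)$ derivatives, and obtained path-by-path uniqueness for
\begin{equation}\label{eq:CG}
\alpha>1-\frac1{2H}.
\end{equation}

This result has been extended to drifts which are only measurable in time by Galeati and Gubinelli~\cite{GGu} and by Galeati and Gerencs\'er~\cite{GGe}. Integrable drifts are treated by Butkovsky, L\^e and Matsuda~\cite{BLM}. Anzeletti, Richard and Tanr\'e~\cite{ART} reach the critical line for pathwise uniqueness in the spaces $B^s_{p,\infty}(\RR)$ with $p<\infty$. Recently Hess-Childs and Rowan~\cite{HR} showed that in the plane the exponent in~\eqref{eq:CG} cannot be lowered for time-dependent drifts. They leave the endpoint open.

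In dimension one more is known. For Brownian motion and time-independent drifts, Bass and Chen~\cite{BC} proved pathwise uniqueness for $\alpha>-1/2$. For $H\le1/2$, Butkovsky and Mytnik~\cite{BM} proved uniqueness in law for $\alpha>1/2-1/(2H)$ in any dimension, and pathwise uniqueness for $d=1$ under a further restriction on $\alpha$. For $H>1/2$ and $d=1$, pathwise uniqueness was obtained by Butkovsky, Ling and Lucertini~\cite{BLL} for bounded drifts when $H<(1+\sqrt5)/4$, and by S\"onmez and Mishura~\cite{SM} for the sign drift and all $H$. We know of no path-by-path uniqueness theorem covering a whole space $\CC^\alpha$ outside~\eqref{eq:CG}.

Our aim is to find, for every $d$ and $H$, the exact set of $\alpha$ for which~\eqref{eq:ode} is well posed for all $b\in L^\infty\CC^\alpha$, the space of fields bounded in time with values in $\CC^\alpha$.

We first say what a solution is. Let $b^N$ be the Littlewood--Paley regularisation of $b$ at scale $2^{-N}$. When $b$ is a distribution, the integral in~\eqref{eq:ode} stands for the uniform limit
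\begin{equation}\label{eq:int}
\int_0^tb(r,x_r)\dd r=\lim_{N\to\infty}\int_0^tb^N(r,x_r)\dd r .
\end{equation}
In~\cite{CG} this limit is controlled by Young integration, which does not cover the whole range that we reach for $d=1$. We therefore use a definition in the manner of Davie's definition for rough equations~\cite{Davie2}. Let $\phi^N_{s,t}$ be the flow of $\mathrm dx=b^N(t,x)\dd t+\mathrm dw$. For a path $x$ and $t_i=i2^{-N}$, define the \emph{defects}
\[
\delta^N_i(x)=x_{t_{i+1}}-\phi^N_{t_i,t_{i+1}}(x_{t_i}),\qquad 0\le i<2^N .
\]

\begin{definition}\label{def:sol}
A continuous path $x$ starting from $x_0$ is a \emph{solution} of~\eqref{eq:ode} if, for some $\epsilon>0$, we have $\max_i|\delta_i^N(x)|=O(2^{-(1+\epsilon)N})$ as $N\to\infty$.
\end{definition}

Theorem~\ref{th:classical} below shows that this agrees with the classical notion and with that of~\cite{CG}. We also use the probabilistic notion of~\cite{BM}. A continuous process $X=B+\theta$, adapted to an admissible filtration (see Section~\ref{sec:not}), is \emph{regular} if for every $p<\infty$
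\begin{equation}\label{eq:regular}
\|\theta_t-\theta_s\|_{L^p(\Omega)}\le K_p|t-s|^{(1+H)/2}.
\end{equation}
A \emph{weak solution} is a regular process which almost surely satisfies \eqref{eq:ode}--\eqref{eq:int} with $w=B$.

\begin{theorem}\label{th:main}
Let $H\in(0,1)$, $x_0\in\RR^d$ and $b\in L^\infty\CC^\alpha$, where
\begin{equation}\label{eq:range}
\alpha>\frac12-\frac1{2H}\quad\text{if }d=1,\qquad\qquad \alpha\ge1-\frac1{2H}\quad\text{if }d\ge2 .
\end{equation}
\begin{enumerate}[i.]
\item For almost every path $w$ of $B$, equation~\eqref{eq:ode} has exactly one solution $X$.
\item The process $X$ is a weak solution adapted to the completed filtration of $B$. Every weak solution driven by $B$ is almost surely equal to $X$.
\item Let $g_n$ be smooth fields which are bounded in $L^\infty\CC^\alpha$ and converge to $b$ in $L^\infty\CC^{\alpha'}$ for some $\alpha'$. The solutions with drift $g_n$ converge uniformly to $X$ in probability.
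\end{enumerate}
If $\alpha\ge1-1/(2H)$, the exceptional set in i.\ does not depend on $x_0$, and $X$ is continuous in $x_0$.
\end{theorem}

Throughout the paper we write
\[
\nu=\min\Big(1,\alpha+\frac1{2H}\Big),\qquad \beta=\frac12+\nu H,
\]
so that~\eqref{eq:range} reads $\nu>1/2$ for $d=1$ and $\nu=1$ for $d\ge2$. A \emph{Young solution} is a path $x$ satisfying \eqref{eq:ode}--\eqref{eq:int} such that $x-w$ is $\kappa$-H\"older for some $\kappa>1/(2\nu)$. For $\nu=1$ these are the controlled solutions of~\cite{CG}.

\begin{theorem}\label{th:classical}
Under the assumptions of Theorem~\ref{th:main} the following hold almost surely.
\begin{enumerate}[i.]
\item If $\nu\min(\beta,1)>1/2$, in particular if $\nu=1$, then $X$ is the unique Young solution.
\item If $b$ is a bounded Borel function, then $X$ is the unique continuous path satisfying~\eqref{eq:ode} with the integral taken in the Lebesgue sense.
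\end{enumerate}
\end{theorem}

Bounded functions belong to $\CC^0$, and $1/2-1/(2H)<0$ for every $H$. This gives the following.

\begin{corollary}
Let $b:[0,1]\times\RR\to\RR$ be bounded and Borel, let $x_0\in\RR$ and let $H\in(0,1)$ be arbitrary. For almost every fBm path, the integral equation~\eqref{eq:ode} has exactly one continuous solution.
\end{corollary}

For $H=1/2$ and any $d$, our results extend Davie's theorem from $L^\infty$ to the larger space $B^0_{\infty,\infty}$. The range~\eqref{eq:range} is the best possible.

\begin{theorem}\label{th:sharp}
Let $H\in(0,1)$ and $x_0=0$.
\begin{enumerate}[i.]
\item Let $d=1$ and $\alpha\le1/2-1/(2H)$. There are smooth fields $g_n$, bounded in $L^\infty\CC^\alpha$ and tending to $0$ in $L^\infty\CC^{\alpha'}$ for all $\alpha'<\alpha$, whose solutions do not converge in probability to $B$.
\item Let $d\ge2$ and $\alpha<1-1/(2H)$. There is $b\in L^\infty\CC^\alpha$ for which~\eqref{eq:ode} almost surely has at least two solutions.
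\end{enumerate}
\end{theorem}

Part ii.\ is essentially due to Hess-Childs and Rowan. They prove non-uniqueness for $H\ge1/2$, and we only deduce the general case from their instability estimate. The mechanism in part i.\ is known as stochastic Stokes drift~\cite{JL}; for ill-posedness in the Brownian case see Kremp and Perkowski~\cite{KP}. Both counterexamples depend on time, and we make no claim of optimality among time-independent drifts.

The proof for $d=1$ rests on a simple observation. Adding a small constant to the drift produces a barrier for all solutions, adapted or not. The same constant is a Cameron--Martin shift of the noise, so the upper and lower barriers have almost the same law. Being ordered, they must be close. Comparison has been combined with changes of measure before, for instance in~\cite{NO,BM}. Here only a constant is removed by the change of measure, and this is why no restriction on $H$ appears.

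At the endpoint each of the $N$ frequency blocks of $\nabla b^N$ contributes a term of order one to the linearised equation. We prove that these contributions are almost uncorrelated. As a result $\nabla\phi^N_{s,t}$ has size at most $e^{CN(t-s)}$, where the triangle inequality would suggest $e^{CN^2(t-s)}$. This is just enough for Shaposhnikov's flow argument~\cite{Sh}. Iterated integrals of the linearised equation are also used, in a subcritical setting, in~\cite{BLM}.

Section~\ref{sec:det} contains the deterministic arguments. Section~\ref{sec:av} studies averages along fBm paths and their adapted perturbations. The two are combined in Section~\ref{sec:proofs}.

\subsection{Notations}\label{sec:not}

Let $\chi$ be a smooth radial function equal to $1$ on the unit ball and supported in $\{|\xi|\le2\}$. We write $b^N$ for the image of $b$ under the spatial Fourier multiplier $\chi(2^{-N}\xi)$, and put $b_0=b^0$ and $b_j=b^j-b^{j-1}$. The space $L^\infty\CC^\alpha$ consists of the fields whose blocks $b_j$ are Borel and satisfy $\|b\|_\alpha=\sup_j2^{j\alpha}\|b_j\|_\infty<\infty$, the supremum being over time and space. Note that $\|b^N\|_\alpha\lesssim\|b\|_\alpha$ and $(b^M)^N=b^N$ for $M>N$. A field is \emph{smooth} if it is Borel and bounded together with all its space derivatives. The $\kappa$-H\"older seminorm of a path is $[\,\cdot\,]_\kappa$.

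Since we may lower $\alpha$, we assume in the proofs that $\alpha=\nu-1/(2H)$ with $1/2<\nu\le1$. We put
\[
\tau_j=2^{-j/H},\qquad e_j(\ell)=\exp\big(-c(\ell/\tau_j)^{2H}\big),\qquad \kappa_0=\frac{1+H}2,
\]
where $c>0$ may decrease from line to line. Then $2^{-j\alpha}=2^{-j\nu}\tau_j^{-1/2}=\tau_j^{\beta-1}$ and $H<\kappa_0<\beta$.

The coordinates of $B$ are independent and their increments have variance $|t-s|^{2H}$. Given a filtration $(\CF_u)$ we write $\EE_u=\EE[\,\cdot\,|\CF_u]$. The filtration is \emph{admissible} if $B$ is adapted and, for every $u$, the process $(B_r-\EE_uB_r)_{r\ge u}$ is Gaussian and independent of $\CF_u$, with i.i.d.\ coordinates of variance $\sigma_{u,r}^2\ge c(r-u)^{2H}$. The bound $\sigma^2_{u,r}\le(r-u)^{2H}$ is automatic. In the Mandelbrot--van Ness representation
\begin{equation}\label{eq:mvn}
B_r=c_H\int_{-\infty}^r\big((r-v)^{H-1/2}-(-v)_+^{H-1/2}\big)\dd W_v
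\end{equation}
the filtration of $W$ is admissible. So are the natural filtration of $B$ and its non-anticipating enlargements.

We denote by $P_{u,r}$ the convolution with the law of $B_r-\EE_uB_r$. A \emph{$j$-block} is a bounded Borel field with spatial spectrum in $\{2^{j-1}\le|\xi|\le2^{j+1}\}$, or in $\{|\xi|\le2\}$ if $j=0$. By~\cite[Lemmas 2.1 and 2.4]{BCD}, a $j$-block satisfies
\begin{equation}\label{eq:bern}
\|\nabla f\|_\infty\lesssim2^j\|f\|_\infty,\qquad \|P_{u,r}f\|_\infty\lesssim e_j(r-u)\|f\|_\infty ,
\end{equation}
and the same is true for the dilates of any other fixed annulus.

Finally, $\|Y\|_p$ is the norm of $L^p(\Omega)$ and $\|Y\|_{p|s}=\|\EE_s|Y|^p\|_{L^\infty}^{1/p}$. If $s\le u$ and $Y$ is $\CF_u$-measurable, then
\begin{equation}\label{eq:prod}
\|Y'Y\|_{p|s}\le\|Y'\|_{p|u}\|Y\|_{p|s}.
\end{equation}

\section{The equation for a fixed path}\label{sec:det}

In this section $w$ is a fixed continuous path with $w_0=0$.

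\subsection{Young solutions}

We adapt the non-linear Young theory of~\cite{CG} to our setting. Let $T_{s,t}f(y)=\int_s^tf(r,y+w_r)\dd r$. We shall see that for every $\eps>0$ and almost every fBm path there is a constant $\Xi$ such that, for all $j$, $y$ and $s\le t$,
\begin{equation}\label{eq:T}
|T_{s,t}b_j(y)|+2^{-j}|\nabla T_{s,t}b_j(y)|\le\Xi\,(1+|y|)^\eps\,2^{-j(\nu-\eps)}(t-s)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:young}
Assume~\eqref{eq:T}. Put $\mu=\nu-2\eps$ and let $\kappa\in(0,1]$ satisfy $\kappa\mu>1/2$. If $\psi$ is $\kappa$-H\"older and $R=1+\|\psi\|_\infty$, then
\begin{equation}\label{eq:young}
\Big|\int_s^tb_j(r,w_r+\psi_r)\dd r-T_{s,t}b_j(\psi_s)\Big|\lesssim\Xi R^\eps2^{-j\eps}[\psi]_\kappa^\mu(t-s)^{1/2+\kappa\mu}.
\end{equation}
\end{lemma}

\begin{proof}
Use~\eqref{eq:T} and $\min(1,2^j|y-z|)\le(2^j|y-z|)^\mu$. For $|y|,|z|\le R$ this gives
\[
|T_{u,v}b_j(y)-T_{u,v}b_j(z)|\lesssim\Xi R^\eps2^{-j\eps}|y-z|^\mu(v-u)^{1/2}.
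\]
Let $\Sigma_n$ be the sum of $T_{u,v}b_j(\psi_u)$ over the $2^n$ equal subintervals $[u,v]$ of $[s,t]$. Since $b_j$ is Lipschitz in space, $\Sigma_n$ tends to the integral. The difference $|\Sigma_{n+1}-\Sigma_n|$ is at most a constant times $2^{n(1/2-\kappa\mu)}$ times the right-hand side of~\eqref{eq:young}, and we sum over $n$.
\end{proof}

\begin{proposition}\label{prop:young}
Assume that $\nu\min(\beta,1)>1/2$ and that~\eqref{eq:T} holds for every $\eps>0$. Fix $\kappa$ with $1/(2\nu)<\kappa<\min(\beta,1)$.
\begin{enumerate}[i.]
\item Let $x^n=w+\psi^n$ satisfy the integral equation on $[s_n,1]$, with drift $b$ or $b^n$ and with $[\psi^n]_\kappa<\infty$. Suppose that $s_n\to0$ and $x^n_{s_n}\to x_0$, and extend $\psi^n$ by a constant to $[0,s_n]$. Then a subsequence of $\psi^n$ converges uniformly to some $\psi$ with $[\psi]_\kappa<\infty$, and $w+\psi$ is a Young solution starting from $x_0$. In particular, Young solutions exist for every $x_0$.
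\item Every Young solution is a solution in the sense of Definition~\ref{def:sol}.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\eps$ so small that $\kappa\mu>1/2$ and $\kappa\le\beta-\eps H$. Let $h=t-s$. For $\tau_j>h$ we use $|T_{s,t}b_j|\lesssim h\tau_j^{\beta-1}\le h\tau_j^{\kappa-1}$, and for $\tau_j\le h$ we use~\eqref{eq:T}. This gives $\sum_j|T_{s,t}b_j(y)|\lesssim(1+|y|)^\eps h^\kappa$. Suppose now that $w+\psi$ satisfies the equation from a time $s$, with drift $b$ or $b^n$, and that $[\psi]_\kappa<\infty$. Then~\eqref{eq:young} yields
\[
[\psi]_\kappa\lesssim\big(1+|\psi_s|+[\psi]_\kappa\big)^\eps\big(1+[\psi]_\kappa^\mu\big).
\]
As $\eps+\mu<1$, the seminorm $[\psi]_\kappa$ is bounded in terms of $|\psi_s|$, uniformly in $s$ and $n$.

In i., a convergent subsequence therefore exists by the Arzel\`a--Ascoli theorem. By~\eqref{eq:T} and~\eqref{eq:young}, the series $\sum_j\int b_j(r,w_r+\psi^n_r)\dd r$ converges uniformly in $n$ and in the limits of integration. So we can pass to the limit term by term. For existence, take $x^n=\phi^n_{0,\cdot}(x_0)$.

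For ii., let $x=w+\psi$ be a Young solution. After decreasing its H\"older exponent, we may take that exponent as $\kappa$. Let $[s,t]=[t_i,t_{i+1}]$ and $h=2^{-N}$. Apply~\eqref{eq:young} to $\psi$ and to $\phi^N_{s,\cdot}(x_s)-w$, whose seminorms are bounded uniformly in $N$ and $i$. We obtain
\[
\delta_i^N(x)=\sum_{j>N}T_{s,t}b_j(\psi_s)+O(h^{1/2+\kappa\mu})=O(h^{1/2+\kappa\mu}).\qedhere
\]
\end{proof}

\subsection{Uniqueness of solutions}

We use two criteria. The first is a comparison principle. Let $D_N$ be the set of multiples of $2^{-N}$ in $[0,1]$.

\begin{lemma}\label{lem:comp}
Let $d=1$. If $x_0\le y_0$ and $\delta^N_i(x)\le\delta^N_i(y)$ for all $i$, then $x\le y$ on $D_N$.
\end{lemma}

\begin{proof}
The maps $\phi^N_{t_i,t_{i+1}}$ are increasing, so the claim follows by induction on $i$.
\end{proof}

The second is a version of Shaposhnikov's argument~\cite{Sh} for approximate flows.

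\begin{lemma}\label{lem:flow}
Suppose that for every $\eps>0$ there is a dyadic $T>0$ with the following property: for every $R$ there is $C$ such that
\begin{equation}\label{eq:holder}
|\phi^N_{s,t}(y)-\phi^N_{s,t}(z)|\le C2^{\eps N}|y-z|^{1-\eps}
\end{equation}
for all $N$, all $s,t\in D_N$ with $0\le t-s\le T$, and all $|y|,|z|\le R$. Then there is at most one solution from each initial point.
\end{lemma}

\begin{proof}
Let $x,x'$ be two solutions, with a common exponent $\epsilon$ in Definition~\ref{def:sol}. Choose $\eps$ such that $1+\eps<(1+\epsilon)(1-\eps)$. For dyadic $s\le t\le s+T$ and large $N$,
\[
x_t-\phi^N_{s,t}(x_s)=\sum_{s\le t_i<t}\Big(\phi^N_{t_{i+1},t}(x_{t_{i+1}})-\phi^N_{t_{i+1},t}\big(x_{t_{i+1}}-\delta^N_i(x)\big)\Big).
\]
By~\eqref{eq:holder} the sum is $O(2^{N(1+\eps-(1+\epsilon)(1-\eps))})$, which tends to zero. The same holds for $x'$. Hence $x_s=x'_s$ implies $x=x'$ on $[s,s+T]\cap[0,1]$, and we iterate.
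\end{proof}

\section{Averages along fractional Brownian paths}\label{sec:av}

From now on $w=B$ and an admissible filtration is fixed. Implicit constants may depend on $d$, $H$, the exponents, and bounds for the $\alpha$-norms of the drifts. They do not depend on $j$, $N$ or the time interval.

\subsection{Averaging for adapted perturbations}

The next lemma is a single-frequency form of L\^e's stochastic sewing argument~\cite{Le}, with the shifted conditioning of Gerencs\'er~\cite{Ge}.

\begin{lemma}\label{lem:av}
Let $p\ge2$, $\kappa,\kappa'>0$ and $h=t-s$. Let $\theta$ and $V$ be continuous adapted processes such that, for $s\le u\le r\le t$,
\[
\|\theta_r-\EE_u\theta_r\|_{2p}\le K(r-u)^\kappa,\qquad\|V_r\|_{2p}\le M,\qquad\|V_r-\EE_uV_r\|_p\le M'(r-u)^{\kappa'}.
\]
If $f$ is a $j$-block with $\|f\|_\infty\le1$, then
\begin{equation}\label{eq:av}
\Big\|\int_s^tf(r,B_r+\theta_r)V_r\dd r\Big\|_p\lesssim M(h\tau_j)^{1/2}+h\big(MK2^j\tau_j^\kappa+M'\tau_j^{\kappa'}\big).
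\end{equation}
If $V=1$, then $2p$ may be replaced by $p$ in the hypothesis, and moreover
\begin{equation}\label{eq:mean}
\Big\|\EE_s\int_s^tf(r,B_r+\theta_r)\dd r\Big\|_p\lesssim\min(h,\tau_j)+hK2^j\tau_j^\kappa .
\end{equation}
The same statements hold with the norms $\|\cdot\|_{p|s}$ throughout.
\end{lemma}

\begin{proof}
Put $X=B+\theta$ and, for $u\le r$,
\[
G^u_r=P_{u,r}f(r,\EE_uX_r)\,\EE_uV_r .
\]
Let $\ell_n=2^{-n}h$, $u_n(r)=\max(s,r-\ell_n)$ and $D^n_r=G_r^{u_{n+1}(r)}-G_r^{u_n(r)}$. Since $f$ is Lipschitz in space, $G^u_r\to f(r,X_r)V_r$ in $L^p$ as $u\uparrow r$, uniformly in $r$. Therefore
\[
\int_s^tf(r,X_r)V_r\dd r=\int_s^tG^s_r\dd r+\sum_{n\ge0}\int_s^tD^n_r\dd r .
\]
By~\eqref{eq:bern} the first term has norm $\lesssim M\min(h,\tau_j)$.

If $r-s\le\ell_{n+1}$, then $D^n_r=0$. Otherwise write $u=u_n(r)$ and $v=u_{n+1}(r)$, so that $r-v=\ell_{n+1}\le r-u\le\ell_n$. Then $\|D^n_r\|_p\lesssim Me_j(\ell_n)$. The tower property gives $P_{u,r}f(r,\EE_uX_r)=\EE_uP_{v,r}f(r,\EE_vB_r+\EE_u\theta_r)$, whence
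\begin{align*}
\EE_uD^n_r={}&\EE_u\big[P_{v,r}f(r,\EE_vX_r)(\EE_vV_r-\EE_uV_r)\big]\\
&+\EE_u\big[P_{v,r}f(r,\EE_vB_r+\EE_v\theta_r)-P_{v,r}f(r,\EE_vB_r+\EE_u\theta_r)\big]\,\EE_uV_r .
\end{align*}
By~\eqref{eq:bern} and H\"older's inequality,
\[
\|\EE_uD^n_r\|_p\lesssim e_j(\ell_n)\big(M'\ell_n^{\kappa'}+MK2^j\ell_n^\kappa\big).
\]
H\"older's inequality is not needed when $V=1$.

Now let $\tilde D^n_r=D^n_r-\EE_{u_n(r)}D^n_r$. For each $a\in[0,\ell_n)$ the variables $\tilde D^n_{s+a+k\ell_n}$, $0\le k<2^n$, are martingale differences. Burkholder's inequality followed by integration in $a$ gives
\[
\Big\|\int_s^t\tilde D^n_r\dd r\Big\|_p\lesssim\ell_n2^{n/2}Me_j(\ell_n)=M(h\ell_n)^{1/2}e_j(\ell_n).
\]
Since $\sum_ne_j(\ell_n)\ell_n^\gamma\lesssim\tau_j^\gamma$ for every $\gamma>0$, we obtain~\eqref{eq:av}. For~\eqref{eq:mean}, note that $\EE_s\tilde D^n_r=0$. Every step is also valid conditionally on $\CF_s$.
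\end{proof}

We record three consequences. The first is a form of the averaging estimate of~\cite{CG,GGu}.

\begin{lemma}\label{lem:T}
For every $\eps\in(0,1)$, the bound~\eqref{eq:T} holds with a random constant satisfying $\EE\,\Xi\lesssim\|b\|_\alpha$.
\end{lemma}

\begin{proof}
Let $a=\eps H/3$ and $p>\max(1/a,3d/\eps)$. Combine Lemma~\ref{lem:av}, for constant $\theta$, with the trivial bound. For $k=0,1,2$ we get
\[
2^{-jk}\|T_{s,t}\nabla^kb_j(y)\|_p\lesssim\|b\|_\alpha2^{-j\alpha}\min\big(h,(h\tau_j)^{1/2}\big)\le\|b\|_\alpha2^{-j(\nu-\eps/3)}h^{1/2+a}.
\]
Let $Y_j(y)=\sum_{k\le2}2^{-jk}\sup_{s<t}(t-s)^{-1/2}|T_{s,t}\nabla^kb_j(y)|$. Kolmogorov's criterion gives $\|Y_j(y)\|_p\lesssim\|b\|_\alpha2^{-j(\nu-\eps/3)}$. By the Sobolev embedding on balls of radius $2^{-j}$, we may take
\[
\Xi=C\sum_j2^{j(\nu-\eps)}\Big(2^{jd}\int_{\RR^d}(1+|y|)^{-\eps p}\,Y_j(y)^p\dd y\Big)^{1/p}.
\]
The expectation of the $j$-th term is $\lesssim\|b\|_\alpha2^{-j\eps/3}$.
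\end{proof}

The second is an a priori bound of the kind found in~\cite{Ge,GGe}.

\begin{lemma}\label{lem:apriori}
Let $g$ be smooth. Let $X=B+\theta$ solve the equation with drift $g$ on $[s_0,1]$, from an integrable $\CF_{s_0}$-measurable point. For $p\ge2$ and $s_0\le s\le t\le1$,
\[
\|\theta_t-\EE_s\theta_t\|_{p|s}\lesssim(t-s)^\beta,\qquad\|\theta_t-\theta_s\|_{p|s}\lesssim(t-s)^{\kappa_0},
\]
with constants depending on $g$ only through $\|g\|_\alpha$.
\end{lemma}

\begin{proof}
Let $K$ be the best constant in the first bound over intervals of length $h\le h_0$. It is finite: comparing $g(r,X_r)$ with $g(r,\EE_sB_r+\theta_s)$ gives a bound $C_gh^{1+H}$, and $\beta\le1+H$. For the blocks with $\tau_j\le h$, Lemma~\ref{lem:av} gives
\[
\sum_{\tau_j\le h}\Big\|\int_s^tg_j(r,X_r)\dd r\Big\|_{p|s}\lesssim\sum_{\tau_j\le h}\big(2^{-j\nu}h^{1/2}+Kh2^{-j(2\nu-1)}\big)\lesssim h^\beta+Kh^{2\beta-H}.
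\]
For the other blocks we subtract an $\CF_s$-measurable term and use $\alpha<1$:
\[
\sum_{\tau_j>h}\int_s^t\|g_j(r,X_r)-g_j(r,\EE_sX_r)\|_{p|s}\dd r\lesssim h\,(h^H+Kh^\beta)\sum_{\tau_j>h}2^{j(1-\alpha)}\lesssim h^\beta+Kh^{2\beta-H}.
\]
Thus $K\le C+CKh_0^{\beta-H}$, and $K\le2C$ if $h_0$ is small. The second bound for $h\le h_0$ follows from the first display and from
\[
\sum_{\tau_j>h}h\|g_j\|_\infty\lesssim h\sum_{\tau_j>h}\tau_j^{\kappa_0-1}\lesssim h^{\kappa_0}.
\]
For $h>h_0$, both bounds follow by adding increments over short intervals.
\end{proof}

The third concerns a regular process $X$ and a field $g\in L^\infty\CC^\alpha$. Lemma~\ref{lem:av} with $\kappa=\kappa_0$ gives
\begin{equation}\label{eq:block}
\Big\|\int_s^tg_j(r,X_r)\dd r\Big\|_p\lesssim2^{-j\nu}(t-s)^{1/2}+2^{-j(\nu-1/2)}(t-s).
\end{equation}
Kolmogorov's criterion then shows that
\begin{equation}\label{eq:tail}
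\Big\|\sup_t\Big|\int_0^tg_j(r,X_r)\dd r\Big|\,\Big\|_p\lesssim2^{-j(\nu-1/2)}.
\end{equation}
In particular, the limit~\eqref{eq:int} exists almost surely along every regular process.

\subsection{The one-step estimate}

We now estimate the defects of an adapted solution. They are always computed with the flows $\phi^N$ of $b^N$, even when the process has another drift.

\begin{proposition}\label{prop:step}
There is $\vartheta>0$ with the following property. Let $g\in L^\infty\CC^\alpha$ and $\eta\in\RR^d$ with $|\eta|\le1$. Let $X$ be a weak solution with drift $g+\eta$. If $\|g^N-b^N\|_\infty\le2^{-N}$, then for all $p$ and $i$
\[
\|\delta^N_i(X)-\eta2^{-N}\|_p\lesssim2^{-(1+\vartheta)N}.
\]
The constant depends on $X$ only through the constants in~\eqref{eq:regular}.
\end{proposition}

\begin{proof}
Lowering $\alpha$, we assume $\nu<1$. Put $\vartheta=H(\nu-1/2)$, $h=2^{-N}$ and $s=t_i$. For $t\in[s,s+h]$ let $Y_t=\phi^N_{s,t}(X_s)$ and $Z=X-Y$. The process $Y$ is regular by Lemma~\ref{lem:apriori}. We have
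\[
Z_t-\eta(t-s)=\int_s^t(g-b^N)(r,X_r)\dd r+\sum_{j\le N}\int_s^t\big(b_j(r,X_r)-b_j(r,Y_r)\big)\dd r .
\]
By~\eqref{eq:block} and the hypothesis on $g^N$, the first integral has norm $\lesssim h^{1/2+\nu}$.

Suppose that, for some $a\in[1/2,1]$,
\begin{equation}\label{eq:boot}
\sup_{s\le t\le s+h}\|Z_t\|_p\lesssim h^a\qquad\text{for all }p .
\end{equation}
By regularity this is true for $a=1/2$. For the blocks with $2^{-j}\le h^a$ we apply~\eqref{eq:block} to $X$ and $Y$ separately. Their total contribution is $\lesssim h^{1/2+a\nu}+h^{1+a(\nu-1/2)}$.

For the blocks with $2^{-j}>h^a$ we write
\[
b_j(r,X_r)-b_j(r,Y_r)=\int_0^1\nabla b_j(r,Y_r+\lambda Z_r)Z_r\dd\lambda .
\]
By~\eqref{eq:boot} and regularity,
\[
\|Z_r-\EE_uZ_r\|_p\lesssim\min\big(h^a,(r-u)^{\kappa_0}\big)\le h^{a\vartheta}(r-u)^{(1-\vartheta)\kappa_0}.
\]
Apply Lemma~\ref{lem:av} with $V=Z$ and $\kappa=\kappa_0$, and recall that $\|\nabla b_j\|_\infty\lesssim2^{j(1-\nu)}\tau_j^{-1/2}$. The $j$-th term is bounded by a constant times
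\[
2^{j(1-\nu)}h^{1/2+a}+2^{j(3/2-\nu)}h^{1+a}+2^{-j(1-\kappa_0)(\nu-1/2)}h^{1+a\vartheta}.
\]
Summing over $2^{-j}>h^a$ and using $\vartheta<\nu-1/2$, we find that~\eqref{eq:boot} implies
\begin{equation}\label{eq:gain}
\|Z_t-\eta(t-s)\|_p\lesssim h^{1/2+a\nu}+h^{1+a\vartheta}\qquad\text{for all }p.
\end{equation}
Hence~\eqref{eq:boot} holds with $\min(1,1/2+a\nu)$ in place of $a$. Since $1/2+a\nu-a\ge\nu-1/2>0$, we reach $a=1$ in finitely many steps. Then~\eqref{eq:gain} with $t=s+h$ is the claim.
\end{proof}

\subsection{The linearised equation at the critical regularity}

In this subsection $\nu=1$, so that $\beta=H+1/2$. Our goal is the following bound.

\begin{theorem}\label{th:jac}
For every $p\ge2$ there is $C_p$ such that, for all $N\ge2$, $y\in\RR^d$ and $s_0\le t$,
\[
\|\nabla\phi^N_{s_0,t}(y)\|_p\le2^{1+C_pN(t-s_0)} .
\]
\end{theorem}

We begin with a Gaussian estimate which separates distant frequencies.

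\begin{lemma}\label{lem:gauss}
There is $k_0=k_0(H)$ with the following property. Let $f$ be a $j$-block and $g$ a $k$-block, with $k>j+k_0$. Let $v\le r\le r'$, and let $y,y'$ be $\CF_v$-measurable. Then
\[
\big|\EE_v\big[f(r',B_{r'}+y')\otimes g(r,B_r+y)\big]\big|\lesssim\|f\|_\infty\|g\|_\infty\,e_j(r'-r)\,e_k(r-v).
\]
\end{lemma}

\begin{proof}
We may assume $v<r$. Put $G=B_r-\EE_vB_r$ and write $B_{r'}-\EE_vB_{r'}=\lambda G+G'$, with $\lambda\in\RR$ and $G'$ independent of $G$. Then
\[
|\lambda|\le\frac{\sigma_{v,r'}}{\sigma_{v,r}}\lesssim\Big(\frac{r'-v}{r-v}\Big)^H.
\]
The variable $G'$ differs from $B_{r'}-\EE_rB_{r'}$ by an $\CF_r$-measurable one, so its coordinates have variance at least $\sigma_{r,r'}^2$. Integrating out $G'$ replaces $f$ by a $j$-block $\tilde f$ with $\|\tilde f\|_\infty\lesssim e_j(r'-r)\|f\|_\infty$. It remains to average the function $\zeta\mapsto\tilde f(\lambda\zeta+z')\otimes g(\zeta+z)$ against the law of $G$, for fixed $z,z'$.

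If $|\lambda|2^{j+1}\le2^{k-2}$, this function has spectrum in $\{2^{k-2}\le|\xi|\le2^{k+2}\}$. Then~\eqref{eq:bern} provides the factor $e_k(r-v)$.

Otherwise $(r'-v)/(r-v)\gtrsim\tau_j/\tau_k$. For $k_0$ large this ratio exceeds $2$, so $r'-r\ge(r'-v)/2$ and $(r'-r)/\tau_j\gtrsim(r-v)/\tau_k$. After decreasing $c$, the factor $e_j(r'-r)$ already obtained supplies both exponentials.
\end{proof}

Fix $N$, $s_0$ and $y$, and let $X_r=B_r+\theta_r=\phi^N_{s_0,r}(y)$. Put $f_j=\nabla b_j$, so that $\|f_j\|_\infty\lesssim\tau_j^{-1/2}$ and $\|\nabla f_j\|_\infty\lesssim\tau_j^{-\beta}$. For an interval $I\subset[s_0,1]$ let
\[
A^j_I=\int_If_j(r,X_r)\dd r,\qquad A_I=\sum_{j\le N}A_I^j .
\]
We write $\EE_I$ and $\|\cdot\|_{p|I}$ for conditioning at the left end of $I$, and $I^-,I^+$ for the left and right halves of $I$. For $|I|=\ell$, Lemmas~\ref{lem:av} and~\ref{lem:apriori} and the trivial bound give
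\begin{equation}\label{eq:Aj}
\|A^j_I\|_{p|I}\lesssim\min(\ell\tau_j^{-1/2},\ell^{1/2}),\qquad|\EE_IA^j_I|\lesssim m_j+\ell,
\end{equation}
where $m_j=\min(\ell\tau_j^{-1/2},\tau_j^{1/2})$. Note that $\sum_jm_j\lesssim\ell^{1/2}$.

The main point is that the leading term in the next estimate does not depend on $N$.

\begin{lemma}\label{lem:cov}
Let $q=5+1/(2H)$. If $|I|=2\ell$, then $\big|\EE_I[A_{I^+}\otimes A_{I^-}]\big|\lesssim\ell+N^q\ell^{3/2}$.
\end{lemma}

\begin{proof}
Let $I^-=[u,u']$ and $\Gamma^{jk}=\EE_u[A^j_{I^+}\otimes A^k_{I^-}]$. Conditioning at time $u'$ and using~\eqref{eq:Aj},
\[
|\Gamma^{jk}|\lesssim m_j\min(\ell\tau_k^{-1/2},\ell^{1/2})+\ell^{3/2}.
\]
The terms $\ell^{3/2}$ contribute at most $CN^2\ell^{3/2}$ in total. Apart from these, the pairs with $k\le j+k_0$ contribute
\[
\lesssim\ell^{1/2}\sum_jm_j\big(1+\log_+(\ell/\tau_j)\big)\lesssim\ell,
\]
and the pairs with $\tau_j\le\ell N^{-2}$ contribute $\lesssim(\ell^{1/2}/N)\cdot N\ell^{1/2}=\ell$.

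There remain the pairs with $k>j+k_0$ and $\tau_j>\ell N^{-2}$. For these we freeze the perturbation. Put $v(r)=\max(u,r-N^{1/H}\tau_k)$ and
\[
\tilde A^j=\int_{I^+}f_j(r',B_{r'}+\EE_u\theta_{r'})\dd r',\qquad\hat A^k=\int_{I^-}f_k(r,B_r+\EE_{v(r)}\theta_r)\dd r .
\]
We have $|\tilde A^j|\lesssim N\ell^{1/2}$. By Lemma~\ref{lem:apriori},
\[
\|A^j_{I^+}-\tilde A^j\|_{2|u}\lesssim\ell\,(\ell/\tau_j)^\beta\le N^3\ell,\qquad\|A^k_{I^-}-\hat A^k\|_{2|u}\lesssim N^{\beta/H}\ell .
\]
Replacing $\Gamma^{jk}$ by $\EE_u[\tilde A^j\otimes\hat A^k]$ in all these pairs therefore costs at most
\[
CN^2\big(N^3+N^{1+\beta/H}\big)\ell^{3/2}\lesssim N^q\ell^{3/2}.
\]
Finally, apply Lemma~\ref{lem:gauss} with $v=v(r)$, and use $r'-r\ge r'-u'$:
\begin{align*}
|\EE_u[\tilde A^j\otimes\hat A^k]|&\lesssim(\tau_j\tau_k)^{-1/2}\int_{I^+}e_j(r'-u')\dd r'\int_{I^-}\big(e_k(r-u)+e^{-cN^2}\big)\dd r\\
&\lesssim m_j\big(m_k+\ell\tau_k^{-1/2}e^{-cN^2}\big).
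\end{align*}
The sum over $j,k\le N$ is $\lesssim\ell+\ell^{3/2}$.
\end{proof}

Let $F_r=\nabla b^N(r,X_r)$, and let $\mathcal D_n(I)$ be the partition of $I$ into $2^n$ equal intervals. Since $F$ is bounded, its iterated integral over $I$ can be written as
\begin{equation}\label{eq:area}
\mathbb A_I:=\iint_{r,r'\in I,\ r<r'}F_{r'}\otimes F_r\dd r\dd r'=\sum_{n\ge0}\sum_{Q\in\mathcal D_n(I)}A_{Q^+}\otimes A_{Q^-}.
\end{equation}

\begin{lemma}\label{lem:rough}
For $p\ge2$ and $|I|\le1/N$ we have $\|A_I\|_{p|I}\lesssim(N|I|)^{1/2}$ and $\|\mathbb A_I\|_{p|I}\lesssim N|I|$.
\end{lemma}

\begin{proof}
Let $a_p=\sup_{|I|\le1/N}|I|^{-1/2}\|A_I\|_{p|I}$, which is finite. Let $\gamma(\ell)$ be the essential supremum of $|\EE_Q[A_{Q^+}\otimes A_{Q^-}]|$, maximised over the intervals with $|Q|=2\ell$. We have three bounds:
\[
\frac{\gamma(\ell)}\ell\lesssim\frac\ell{\tau_N}\ \text{ for all }\ell,\qquad
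\frac{\gamma(\ell)}\ell\lesssim1\ \text{ for }\ell\le N^{-2q},\qquad
\frac{\gamma(\ell)}\ell\lesssim a_2(1+N\ell^{1/2})\ \text{ for }\ell\le\frac1N .
\]
The first follows from $|F|\lesssim\tau_N^{-1/2}$, and the second is Lemma~\ref{lem:cov}. The third follows from $|\EE_{Q^+}A_{Q^+}|\lesssim\ell^{1/2}+N\ell$, a consequence of~\eqref{eq:Aj}.

Let $|I|\le1/N$ and $\ell_n=2^{-n}|I|$. There are $O(N)$ values $\ell_n$ between $\tau_N$ and $N^{-2q}$, and $O(\log N)$ values above $N^{-2q}$. Hence
\begin{equation}\label{eq:sum}
\sum_{n\ge0}2^n\gamma(\ell_{n+1})\lesssim|I|\,(N+a_2N^{1/2}).
\end{equation}
The squared Euclidean norm $|A_I|^2$ is twice a contraction of $\mathbb A_I$. So~\eqref{eq:area} and~\eqref{eq:sum} give $a_2^2\lesssim N+a_2N^{1/2}$, that is, $a_2\lesssim N^{1/2}$.

For general $p$, centre each term of~\eqref{eq:area} by its conditional expectation. Apply Burkholder's inequality at each level $n$, together with~\eqref{eq:prod}. This gives
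\[
\|\mathbb A_I\|_{p|I}\lesssim N|I|+\sum_{n\ge0}2^{n/2}a_p^2\,\ell_n\lesssim(N+a_p^2)|I| .
\]
It follows that $a_{2p}^2\lesssim N+a_p^2$. Induction over $p=2,4,8,\dots$ proves both bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:jac}]
Let $J_I$ be the propagator of $\dot J=FJ$ across $I$, so that $\nabla\phi^N_{s_0,t}(y)=J_{[s_0,t]}$. Put $R_I=J_I-\mathrm{Id}-A_I$. The identity $J_I=J_{I^+}J_{I^-}$ reads
\[
R_I=R_{I^+}+R_{I^-}+(A_{I^+}+R_{I^+})(A_{I^-}+R_{I^-}).
\]
Since $|R_Q|\le C_N|Q|^2$, we can iterate this to obtain
\[
R_I=\sum_{n\ge0}\sum_{Q\in\mathcal D_n(I)}(A_{Q^+}+R_{Q^+})(A_{Q^-}+R_{Q^-}).
\]
The products $A_{Q^+}A_{Q^-}$ add up to a contraction of $\mathbb A_I$. Define
\[
\rho(h)=\sup_{|I|\le h}\frac{\|R_I\|_{p|I}}{N|I|},
\]
which tends to $0$ as $h\to0$. For $h\le1/N$, Lemma~\ref{lem:rough} and~\eqref{eq:prod} give
\[
\rho(h)\le C\big(1+(Nh)^{1/2}\rho(h/2)+Nh\,\rho(h/2)^2\big),
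\]
with $C$ independent of $N$. Choose $c_p$ small. Then for $h\le c_p/N$ the bound $\rho(h/2)\le2C$ implies $\rho(h)\le2C$, and so $\rho(c_p/N)\le2C$. After decreasing $c_p$, we have $\|J_I\|_{p|I}\le2$ in operator norm whenever $|I|\le c_p/N$. Now split $[s_0,t]$ into at most $1+N(t-s_0)/c_p$ such intervals and use~\eqref{eq:prod}.
\end{proof}

\section{Regularisation by fractional Brownian paths}\label{sec:proofs}

We use the following consequence of Markov's inequality and the Borel--Cantelli lemma. If random variables $\xi^N_i$, $0\le i<2^N$, satisfy $\|\xi^N_i\|_p\lesssim2^{-(1+\vartheta)N}$ for all $p$, then almost surely
\begin{equation}\label{eq:BC}
\max_i|\xi^N_i|=O\big(2^{-(1+\vartheta/2)N}\big).
\end{equation}

\subsection{Uniqueness of solutions}\label{sec:uniq}

\paragraph{The case $d=1$, $\nu>1/2$.}
Let $X^{N,\pm}$ be the solutions from $x_0$ with the smooth drifts $b^{N+1}\pm N^{-2}$. They are regular uniformly in $N$, by Lemma~\ref{lem:apriori}. Proposition~\ref{prop:step} and~\eqref{eq:BC} show that almost surely
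\[
\max_i\big|\delta^N_i(X^{N,\pm})\mp N^{-2}2^{-N}\big|=O\big(2^{-(1+\vartheta/2)N}\big).
\]
Fix such a path of $B$, and let $x$ be any solution from $x_0$. For large $N$ we have $\delta^N_i(X^{N,-})\le\delta^N_i(x)\le\delta^N_i(X^{N,+})$ for all $i$. By Lemma~\ref{lem:comp},
\begin{equation}\label{eq:squeeze}
X^{N,-}\le x\le X^{N,+}\qquad\text{on }D_N .
\end{equation}

The function $\iota(t)=t$ belongs to the Cameron--Martin space of $B$ on $[0,1]$. Indeed, by the spectral representation, the Cameron--Martin space of the two-sided fBm contains every $f$ with $f(0)=0$ and $\int|\xi|^{1+2H}|\hat f(\xi)|^2\dd\xi<\infty$. It therefore contains a smooth compactly supported extension of $\iota$. Consequently the total variation distance between the laws of $B+\eta\iota$ and $B$ is at most $C|\eta|$.

Now $X^{N,\pm}$ are the images of $B\pm N^{-2}\iota$ under one and the same map, namely the solution map of the drift $b^{N+1}$. Hence, for every $t$,
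\[
\EE\big[\arctan X^{N,+}_t-\arctan X^{N,-}_t\big]\lesssim N^{-2}.
\]
The variables inside the expectation are non-negative, by the comparison theorem for Lipschitz equations. Summing over $N$, we see that almost surely they tend to zero for every dyadic $t$. By~\eqref{eq:squeeze}, any two solutions agree at dyadic times, and so everywhere.

\paragraph{The case $\nu=1$.}
Given $\eps\in(0,1)$, choose $p>\max(d,4)/\eps$ and a dyadic $T\le\eps/(2C_p)$. By Theorem~\ref{th:jac}, for every $R$,
\[
\EE\sum_{N\ge2}\ \sum_{\substack{s,t\in D_N\\0\le t-s\le T}}2^{-\eps Np}\int_{|y|\le R}|\nabla\phi^N_{s,t}(y)|^p\dd y\lesssim\sum_N2^{N(2-\eps p/2)}<\infty .
\]
Morrey's inequality now gives~\eqref{eq:holder} almost surely. Taking countably many $\eps$ and $R$, we conclude from Lemma~\ref{lem:flow} that almost surely there is at most one solution from every initial point.

\subsection{Existence and stability}

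\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $g_n$ be as in iii., for example $g_n=b^n$, and let $X^n$ be the corresponding solutions. By Lemma~\ref{lem:apriori} they are regular uniformly in $n$. So the laws of $(X^n,B)$ on the space of pairs of continuous paths are tight. Let $\pi$ be a limit point.

For fixed $N$ we have $\|g_n^N-b^N\|_\infty\to0$, and $\delta^N_i$ is a continuous function of the pair $(x,w)$. Proposition~\ref{prop:step} therefore gives $\|\delta^N_i\|_{L^p(\pi)}\lesssim2^{-(1+\vartheta)N}$ for all $p$. By~\eqref{eq:BC}, for $\pi$-almost every $(x,w)$ the path $x$ is a solution driven by $w$. By Section~\ref{sec:uniq}, the conditional law of $x$ given $w$ is then the Dirac mass at the unique solution $\mathcal X(w)$. This proves i. It also shows that $\mathcal X$ is measurable and that $(X^n,B)\to(\mathcal X(B),B)$ in law.

For any continuous map $\mathcal X'$ of the path space we deduce that
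\[
\EE\big[1\wedge\|X^n-\mathcal X'(B)\|_\infty\big]\to\EE\big[1\wedge\|\mathcal X(B)-\mathcal X'(B)\|_\infty\big].
\]
The right-hand side can be made arbitrarily small. Hence $X^n\to X:=\mathcal X(B)$ in probability, which is iii.

It follows that $X$ is adapted and, by Fatou's lemma, regular. Take $g_n=b^n$. For $n>m$, the bound~\eqref{eq:tail} gives
\[
\Big\|\sup_t\Big|X^n_t-x_0-B_t-\int_0^tb^m(r,X^n_r)\dd r\Big|\,\Big\|_2\lesssim2^{-m(\nu-1/2)}.
\]
Letting $n\to\infty$ and then $m\to\infty$ shows that $X$ is a weak solution. Conversely, by Proposition~\ref{prop:step} with $g=b$ and $\eta=0$, and by~\eqref{eq:BC}, any weak solution is almost surely a solution in the sense of Definition~\ref{def:sol}. It therefore equals $\mathcal X(B)$. This proves ii.

Finally let $\nu=1$. Uniqueness holds for all $x_0$ outside a single null set. By Lemma~\ref{lem:T} and Proposition~\ref{prop:young}, so does existence. Continuity in $x_0$ follows from Proposition~\ref{prop:young}\,i.\ and uniqueness.
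\end{proof}

\subsection{The integral equation}

\begin{proof}[Proof of Theorem~\ref{th:classical}]
Part i.\ follows from Lemma~\ref{lem:T}, Proposition~\ref{prop:young} and Theorem~\ref{th:main}.

For ii., we may replace $\alpha$ by $\max(\alpha,0)$ before defining $\nu$ and $\beta$. Then either $\nu=1$, or $\nu\ge1/(2H)$ and $\beta\ge1$. In both cases part i.\ applies. If $x$ satisfies~\eqref{eq:ode} in the Lebesgue sense, then $x-B$ is Lipschitz. So is $X-B$, because $\|b^n\|_\infty\lesssim\|b\|_\infty$. It is therefore enough to show that almost surely, for all Lipschitz $\psi$ at once, the limit~\eqref{eq:int} along $B+\psi$ is the Lebesgue integral. We follow an idea from~\cite{Davie}.

Fix $R$, and let $\Lambda$ be the set of paths with $\|\psi\|_\infty+[\psi]_1\le R$. For a scalar function $g$ with $0\le g\le1$, put
\[
S(g)=\sup_{\psi\in\Lambda}\int_0^1g(r,B_r+\psi_r)\dd r .
\]
Suppose first that $g$ is continuous with compact support. Then $g^n\to g$ uniformly and $\|g\|_0\lesssim1$. We also have $\int_0^1\sup_y|g^n(r,y)|\dd r\lesssim2^{nd}\|g\|_{L^1}$. To the blocks with $j>n$ apply Lemmas~\ref{lem:T} and~\ref{lem:young}, with $\kappa=1$ and with $\min(1,1/(2H))>1/2$ in place of $\nu$. For some $\eps>0$ and all $n$ we obtain
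\[
\EE S(g)\lesssim2^{nd}\|g\|_{L^1}+2^{-n\eps}.
\]
By monotone convergence, the same bound holds for the indicator function of any open subset of $[0,1]\times\RR^d$.

Now $b^N\to b$ almost everywhere. By Egorov's theorem there are open sets $U_k$, of measure at most $2^{-k}$, outside which the convergence is uniform on bounded sets. Then $\EE S(\mathbf 1_{U_k})\to0$, and so $\inf_kS(\mathbf 1_{U_k})=0$ almost surely. For every $\psi\in\Lambda$ and every $k$,
\[
\limsup_{N\to\infty}\int_0^1|b^N-b|(r,B_r+\psi_r)\dd r\lesssim\|b\|_\infty S(\mathbf 1_{U_k}).
\]
Taking the infimum over $k$ and letting $R$ run through the integers completes the proof.
\end{proof}

\subsection{Optimality of the thresholds}

\begin{proof}[Proof of Theorem~\ref{th:sharp}\,i]
Put $\alpha_*=1/2-1/(2H)<0$, $\lambda=2^n$ and $\tau=\lambda^{-1/H}$, and define
\[
g_n(t,x)=\lambda^{-\alpha_*}\cos(\lambda x-t/\tau).
\]
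Then $\|g_n\|_\alpha\lesssim\lambda^{\alpha-\alpha_*}$ for every $\alpha$, so $g_n$ has the required bounds. Let $X^n$ be the solution with drift $g_n$. The process $\tilde B_r=\lambda B_{\tau r}$ is an fBm, and $\psi_r=\lambda(X^n-B)_{\tau r}$ satisfies
\[
\dot\psi_r=\eps G_r,\qquad G_r=\cos(\tilde B_r+\psi_r-r),\qquad\eps=\lambda^{\alpha_*}.
\]
Since $\eps^2=\lambda\tau$, we have
\begin{equation}\label{eq:stokes}
X^n_1-B_1=\tau\int_0^{1/\tau}\eps^{-1}G_r\dd r .
\end{equation}

We use the filtration of the representation~\eqref{eq:mvn} of $\tilde B$. Let $L=n^{1/H}$. For $r\ge L$ put $u=r-L$ and $\Theta_v=\tilde B_v+\psi_u-v$. We have $\psi_r-\psi_u=\eps\int_u^r\cos\Theta_v\dd v+O(\eps^2L^2)$, and therefore
\[
G_r=\cos\Theta_r-\frac\eps2\int_u^r\big(\sin(\Theta_r+\Theta_v)+\sin(\Theta_r-\Theta_v)\big)\dd v+O(\eps^2L^2).
\]
Conditionally on $\CF_u$, both $\Theta_r$ and $\Theta_r+\Theta_v$ are Gaussian with variance at least $cL^{2H}=cn^2$, because the kernel in~\eqref{eq:mvn} is positive at positive times. Thus, uniformly in $r$ and in the sample point,
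\[
\eps^{-1}\EE_uG_r=-\frac12\int_u^r\EE_u\sin(\Theta_r-\Theta_v)\dd v+o(1).
\]
Conditioning at time $v$ gives $|\EE_u\sin(\Theta_r-\Theta_v)|\le e^{-c(r-v)^{2H}}$. Moreover $\EE\sin(\Theta_r-\Theta_v)=-\sin(r-v)\,e^{-(r-v)^{2H}/2}$. Hence $\eps^{-1}\EE_{r-L}G_r$ is uniformly bounded, and its mean tends, uniformly in $r$, to
\[
c_*=\frac12\int_0^\infty e^{-v^{2H}/2}\sin v\dd v .
\]
This constant is positive because the exponential is strictly decreasing.

In~\eqref{eq:stokes} the interval $[0,L]$ contributes at most $\tau L/\eps\to0$. The variables $G_r-\EE_{r-L}G_r$ are bounded and are orthogonal at distance larger than $L$. Their contribution has second moment $\lesssim\tau L/\eps^2=L/\lambda\to0$. So $X^n_1-B_1$ is bounded in $L^2$ and its mean tends to $c_*>0$. It cannot tend to zero in probability.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sharp}\,ii]
We may increase $\alpha$, so we assume that it is a non-integer close enough to $1-1/(2H)$ that $\nu\min(\beta,1)>1/2$. We use the following result of~\cite[Theorem 1.9]{HR}. For $\alpha<1/2$ there are deterministic times $T^n\to0$ and a random field $v$ on $[0,1]\times\RR^2$, smooth for $t>0$ and surely bounded in $L^\infty\CC^\alpha$, with this property. For every deterministic path $w$ which is H\"older of some exponent larger than $1/(2(1-\alpha))$,
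\begin{equation}\label{eq:HR}
\lim_{n\to\infty}\limsup_{\delta\to0}\limsup_{|y-z|\to0}\limsup_{m\to\infty}\PP\big(|x^{m,y}_{T^n}-x^{m,z}_{T^n}|<\delta\big)=0 .
\end{equation}
Here $x^{m,y}$ is the classical solution with drift $v$ started from $y$ at time $T^m$, and $\PP$ refers to $v$. Since $1/(2(1-\alpha))<H$, this applies to almost every fBm path. For $d>2$ we extend $v$ by zero components, independently of the extra variables.

Take $y_k\to0$ in $\RR^2\setminus\{0\}$. Let $\mathcal U$ be the event that
\[
\lim_{k\to\infty}\limsup_{m\to\infty}|x^{m,y_k}_{T^n}-x^{m,0}_{T^n}|=0\qquad\text{for every }n .
\]
By~\eqref{eq:HR} and Fatou's lemma, $\PP(\mathcal U)=0$ for almost every $w$. By Fubini's theorem we can fix a realisation $b$ of $v$ for which $\mathcal U$ fails for almost every $w$. By Lemma~\ref{lem:T} we may also assume~\eqref{eq:T} for every $\eps$.

For such a $w$ there are $n$ and $m_k\to\infty$ such that, along a subsequence, $x^{m_k,y_k}_{T^n}$ and $x^{m_k,0}_{T^n}$ stay a positive distance apart. Since $b$ is smooth for $t>0$, these paths satisfy \eqref{eq:ode}--\eqref{eq:int} from time $T^{m_k}$, and they are Lipschitz perturbations of $w$. Proposition~\ref{prop:young} then produces two solutions from $0$ which differ at time $T^n$.
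\end{proof}

\end{document}
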